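\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Rm}{Remark}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\vx}{\vec{\xi}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bx}{\hfill$\Box$}

\begin{document}
\title{The Willmore Energy in Regular Homotopy Classes of Immersed Surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We study the problem, going back to Pinkall and Kusner, of minimizing the Willmore energy in a regular homotopy class of closed surfaces immersed in $\R^3$. We prove that the infimum never exceeds $12\pi$. This constant is optimal, it replaces Kusner's bound $20\pi$, and it is the exact value in every class of odd Euler characteristic. For the non standard class of tori it disproves Kusner's conjecture that the diagonal double cover of the Clifford torus, of energy $4\pi^2$, is minimizing. Below $12\pi$ we prove a compactness theorem in Rivi\`ere's space of weak immersions which keeps track of the regular homotopy invariant. It gives a smooth minimizer in each of the two classes of figure-eight Klein bottles. It also shows that for non standard tori the infimum either equals $12\pi$ or is attained.}

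\medskip

\noindent{\bf Math. Class.} 49Q10, 53A05, 53A30, 57R42, 58E30.

\section{Introduction}

This paper is concerned with the least bending energy that a surface in $\R^3$ can reach by moving through immersions.

\medskip

Let $\Sigma$ be a closed connected surface, orientable or not, and let $\vP:\Sigma\to\R^3$ be a smooth immersion. We write $g$ for the induced metric, $\vec n$ for a local unit normal, $\vec{\mathbb I}$ for the second fundamental form and $\vec H=\frac12 tr_g\vec{\mathbb I}$ for the mean curvature vector. The {\it Willmore energy} is
\[
W(\vP):=\int_\Sigma|\vec H|^2\,dvol_g\quad.
\]
It is unchanged by M\"obius transformations whose pole is not on the surface, and the Gauss-Bonnet theorem gives
\begin{equation}\label{GB}
\int_\Sigma|\vec{\mathbb I}|^2\,dvol_g=4\,W(\vP)-4\pi\chi(\Sigma)\quad.
\end{equation}
By the Li-Yau inequality \cite{LY}, an immersion with a point of multiplicity $k$ has energy at least $4\pi k$.

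Two immersions belong to the same {\it regular homotopy class} if, after composing one of them with a diffeomorphism, they are joined by a path of immersions. Pinkall \cite{Pi} proved that a class $\cC$ is determined by the topological type of $\Sigma$ and by the {\it Brown invariant} $\beta(\cC)\in\Z_8$, which we recall in section II. The possible values are the following.
\begin{itemize}
\item[i)] If $\Sigma$ is orientable, then $\beta=0$ or, in positive genus, $\beta=4$. The classes with $\beta=4$ are called {\it twisted}.
\item[ii)] If $\Sigma$ is a connected sum of $h$ projective planes, then $\beta$ is any sum of $h$ terms equal to $\pm1$. The classes with $h=2$ and $\beta=\pm2$ are the {\it figure-eight Klein bottles}.
\end{itemize}
The problem is to compute
\[
W(\cC):=\inf_{\vP\in\cC}W(\vP)
\]
and to decide whether it is attained. It was studied systematically by Kusner in \cite{Ku2}.

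\medskip

For orientable surfaces with $\beta=0$ one has $W(\cC)<8\pi$, and a minimizer exists by the work of Simon \cite{Si} and Bauer-Kuwert \cite{BK}. For the torus it is the Clifford torus, by Marques-Neves \cite{MN}. The two classes of projective planes have minimizers of energy $12\pi$, found by Bryant \cite{Br} and Kusner \cite{Ku1}. In general Kusner \cite{Ku2} obtained the bound $W(\cC)<20\pi$.

For twisted tori Kusner proposed an explicit minimizer (see \cite{Ku2}, and the discussion in \cite{MR}). Write the Clifford torus as $\R^2/\langle a,b\rangle$, where $a$ and $b$ are its two generating circles. The candidate is the {\it diagonal double cover} $\R^2/\langle a+b,a-b\rangle$, whose energy is $4\pi^2$. For figure-eight Klein bottles the natural candidate is Lawson's surface $\tau_{2,1}$ \cite{La}; see \cite{BeK} for recent work related to its conjectured minimality. To our knowledge no minimizer was known to exist in any class with $\beta\ne0$ other than the projective planes. Mondino and Rivi\`ere \cite{MR} studied the corresponding problem for tori with the more coercive frame energy. In $\R^n$ with $n\ge4$ non orientable surfaces can be embedded with energy below $8\pi$, see \cite{BHM} and \cite{KKMS}, and the situation is quite different.

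\medskip

The difficulty is that a class with $\beta\neq0$ contains no embedding. Its energy is therefore at least $8\pi$, which is the level where the usual existence proofs stop. Moreover one has to control the class of the limit, so that one must work with the immersions themselves and not only with their images.

A framework of this kind was introduced by Rivi\`ere in \cite{Ri2}; see also Kuwert-Li \cite{KL}. We call {\it weak immersion} of $\Sigma$ a map $\vP\in W^{2,2}\cap W^{1,\infty}(\Sigma,\R^3)$ such that, for some reference metric and some $c_0>0$,
\begin{equation}\label{weak}
|d\vP|\le c_0^{-1}\qquad\mbox{and}\qquad|d\vP\wedge d\vP|\ge c_0\qquad\mbox{a.e.}
\end{equation}
The idea of \cite{Ri2} is to put a minimizing sequence in conformal gauge, to normalize it by M\"obius transformations, and to take the limit among weak immersions. It rests on the three following results. In conformal coordinates we write $e^\la=|\p_x\vP|=|\p_y\vP|$.

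\begin{Th}\label{th-conf}{\bf [Control of the conformal factor]} (\cite{MS}, \cite[theorem 5.1.1]{He}, \cite{Ri2})
Let $\vP_k$ be smooth conformal immersions of the disc $D^2$ into a fixed ball of $\R^3$, with bounded areas and with $\int_{D^2}|\nabla\vec n_k|^2\le2\pi$. Along a subsequence, either $\la_k\to-\infty$ locally uniformly, or $\la_k$ is bounded in $L^\infty_{loc}$ and $\vP_k$ converges weakly in $W^{2,2}_{loc}$ to a conformal map which is locally a weak immersion.\bx
\end{Th}
Indeed, in a Coulomb frame $\Delta\la_k$ is a sum of Jacobians, so that by Wente's inequality $\la_k$ differs from a harmonic function by a bounded one.

\begin{Th}\label{th-branch}{\bf [Branch points]} (\cite[appendix]{Ri2}, \cite[section 3]{KL})
Let $\vx$ be a conformal map which is locally a weak immersion of $D^2\setminus\{0\}$, with finite area and with $\int|\vec{\mathbb I}|^2dvol_g<\infty$. Then, near $0$, $\vx$ is in $W^{2,2}\cap W^{1,\infty}$ and
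\begin{equation}\label{branch}
\la=(\theta-1)\log|z|+\omega\quad,\qquad\omega\in C^0\cap W^{1,2}\quad,
\end{equation}
for an integer $\theta=\theta(0)\ge1$. If $\vx$ is defined on a closed surface and has finitely many such points, then for every $y\in\R^3$
\begin{equation}\label{LY}
4\pi\sum_{\vx(a)=y}\theta(a)\le W(\vx)\quad.
\end{equation}\bx
\end{Th}

\begin{Th}\label{th-reg}{\bf [Regularity]} (\cite{Ri1}, \cite{Ri2})
Let $\vx$ be a conformal weak immersion such that $\frac{d}{dt}W(\vx+t\vec w)|_{t=0}=0$ for every smooth $\vec w$. Then $\vx$ is a smooth Willmore immersion.\bx
\end{Th}

In \cite{Ri2} branch points are removed by means of (\ref{LY}) and of the bound $8\pi$. We shall see that the same weak convergence also carries Pinkall's invariant, and that this invariant forbids branch points of even multiplicity. The threshold of the method then becomes $12\pi$. At that level triple branch points appear, and they can be used to build competitors in every class. This is our first main result.

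\begin{Th}\label{th-12}{\bf [The sharp bound for regular homotopy classes]}
For every regular homotopy class $\cC$ of closed connected surfaces in $\R^3$,
\[
W(\cC)\le12\pi\quad.
\]
Equality holds whenever the Euler characteristic is odd. In particular there are twisted tori of energy smaller than $4\pi^2$, and Kusner's conjecture is false.\bx
\end{Th}

\begin{Rm}
No perturbation argument of second order could detect this. By Weiner's formula \cite{We} the second variation of $W$ at the diagonal double cover is a positive multiple of $\int u(\Delta+2)(\Delta+4)u$. The eigenvalues of $-\Delta$ are the numbers $2(m^2+n^2)$ with $(m,n)\in\Z^2\cup(\Z+\frac12)^2$, and none lies in $(2,4)$. So the double cover is stable. Our competitors are close to a triple cover of the round sphere by the hexagonal torus.\bx
\end{Rm}

To {\it add a handle} to a class means to replace $\Sigma$ by $\Sigma\,\#\,T^2$ and to keep $\beta$. Our second main result is the following.

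\begin{Th}\label{th-ex}{\bf [Existence of minimizers below $12\pi$]}
Let $\cC$ be either any class with $\beta=\pm2$, or a twisted orientable class with $W(\cC)<12\pi$. Then there is a smooth Willmore immersion $\vx$, minimizing $W$ in its own class $\cC'$, such that
\[
W(\vx)=W(\cC)>8\pi
\]
and such that $\cC$ is obtained from $\cC'$ by adding finitely many handles, possibly none.\bx
\end{Th}
In Euler characteristic zero there is no handle to remove, and we get the following.

\begin{Co}\label{co}{\bf [Klein bottles and tori]}
Each of the two classes of figure-eight Klein bottles contains a smooth minimizer of $W$, and its energy lies in $(8\pi,10\pi)$. For twisted tori $8\pi<W(\cC)\le12\pi$, and if the second inequality is strict there is a smooth minimizer.\bx
\end{Co}

We do not determine the exact infimum for twisted tori. We expect that it is $12\pi$ and is not attained, but we have no proof of this. Nor do we decide whether Lawson's surface is the minimizing figure-eight Klein bottle.

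Several ingredients of the proofs are known. That branch points in $\R^3$ compatible with a spin structure have odd multiplicity is visible in the spinor representation \cite{KS}. Spin structures of covers with odd ramification were studied by Serre \cite{Ser}. Enneper's surface occurs as a bubble at a triple branch point in Marque's work \cite{Mq}. Catenoidal necks go back to K\"uhnel-Pinkall \cite{KP}, and the slow rotation of a tangent plane at small cost is the phenomenon behind Toro's examples \cite{To}. Limits along degenerating conformal structures were analysed in \cite{KL} and \cite{CL}.

\medskip

The paper is organized as follows. In section II we extend Pinkall's invariant to weak immersions and compute it around a branch point. Section III contains the proof of theorem~\ref{th-12}. Section IV contains the proofs of theorem~\ref{th-ex} and corollary~\ref{co}. Three auxiliary lemmas are collected in the appendix.

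\section{The regular homotopy class of a weak immersion.}

\subsection{Definitions and notations.}

Homology is taken with coefficients in $\Z_2$, and $b(\Sigma):=\dim H_1(\Sigma)$. Let $\gamma$ be a smooth simple closed curve and let $\vP$ be an immersion defined near $\gamma$. After a small perturbation, $\vP$ embeds a thin band around $\gamma$. We let $q_{\vP}(\gamma)\in\Z_4$ be the linking number of the core of this band with its boundary, that is, its number of half twists. We use the following facts from \cite{Pi}.

\begin{itemize}
\item[(Q1)] $q_{\vP}(\gamma)$ is unchanged by isotopies of $\gamma$, and it depends only on the homotopy class of $d\vP$ among injective bundle maps $T\Sigma|_\gamma\to\R^3$. If $\gamma$ is two-sided, it equals $0$ when the loop of frames (tangent, conormal, normal) is non trivial in $\pi_1(SO(3))$, and $2$ otherwise. If $\gamma$ is one-sided, it equals $\pm1$. A reflection of $\R^3$ changes $q$ into $-q$.
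\item[(Q2)] If $\vP$ is an immersion of the closed surface $\Sigma$, then $q_{\vP}$ defines a map $H_1(\Sigma)\to\Z_4$ with $q(0)=0$ and $q(x+y)=q(x)+q(y)+2\,x\cdot y$.
\item[(Q3)] The Brown invariant is defined by
\begin{equation}\label{gauss}
e^{i\pi\beta/4}=2^{-b(\Sigma)/2}\sum_{x\in H_1(\Sigma)}i^{q(x)}\quad.
\end{equation}
It satisfies $\beta\equiv\chi(\Sigma)$ mod $2$, and it vanishes for embeddings.
\end{itemize}

Two consequences of (Q1) will be used often. First, if $\vP$ takes values in a plane, then $q_{\vP}(\gamma)$ is $0$ or $2$ according as the rotation number of $\vP\circ\gamma$ is odd or even. Second, $q$ is unchanged by an orientation preserving M\"obius transformation $\Xi$ whose pole is off the surface. Indeed $d\Xi$ takes values in $GL^+(3)$ and is defined on a simply connected set.

\begin{Lm}\label{lm-cut}{\bf [Cutting lemma]}
Let $\gamma^1,\dots,\gamma^r$ be disjoint two-sided simple closed curves in $\Sigma$ on which $q$ vanishes. Cut $\Sigma$ along them and close the pieces with discs, obtaining $\Sigma_1,\dots,\Sigma_N$. Then $q$ induces a quadratic form on each $H_1(\Sigma_i)$, and the Brown invariants $\beta_i$ of these forms satisfy
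\[
\sum_i\beta_i=\beta\quad,\qquad\sum_ib(\Sigma_i)\le b(\Sigma)\quad.
\]\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-cut}.}
Let $I\subset H_1(\Sigma)$ be the span of the $\gamma^j$. Then $I\subset I^\perp$, $q|_I=0$ and $I^\perp/I=\bigoplus_iH_1(\Sigma_i)$. For $y\in I$ we have $q(x+y)=q(x)+2\,x\cdot y$. So $q$ descends to $I^\perp/I$, and a coset $x+I$ with $x\notin I^\perp$ contributes $0$ to (\ref{gauss}). Since $b(\Sigma)=2\dim I+\dim I^\perp/I$, the normalized sum (\ref{gauss}) for $\Sigma$ is the product of those for the $\Sigma_i$.\bx

\subsection{Continuity under weak convergence.}

By lemma~\ref{lm-moll}, the mollifications $\vP^\ep$ of a weak immersion $\vP$ are smooth immersions for small $\ep$, and they are regularly homotopic to each other. We define $q_{\vP}$, $\beta(\vP)$ and the class of $\vP$ to be those of $\vP^\ep$. The definition of $q_{\vP}(\gamma)$ only requires $\vP$ to be a weak immersion near $\gamma$. The same lemma gives $W(\vP^\ep)\to W(\vP)$, so that
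\begin{equation}\label{relax}
W(\vP)\ge W(\cC)\qquad\mbox{for every weak immersion $\vP$ in the class $\cC$.}
\end{equation}
The next lemma is an instance of a principle due to White \cite{Wh}.

\begin{Lm}\label{lm-cont}
Let $\vP_k$ and $\vP$ be weak immersions of a neighborhood $U$ of a simple closed curve $\gamma$, all satisfying (\ref{weak}) with the same $c_0$. If $\vP_k\rightharpoonup\vP$ in $W^{2,2}(U)$, then $q_{\vP_k}(\gamma)=q_{\vP}(\gamma)$ for $k$ large.\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-cont}.}
It is enough to prove the equality along some subsequence of any given subsequence. By lemma~\ref{lm-moll} we may assume, after shrinking $U$ and $c_0$, that the $\vP_k$ are smooth. Let $\vec\Psi_k\to\vP$ be mollifications of $\vP$. By Rellich's theorem $d\vP_k-d\vec\Psi_k\to0$ in $L^2(U)$.

Move $\gamma$ by the flows of finitely many vector fields which span the tangent planes. This gives isotopic curves $\gamma_t$, with $t$ in a small Euclidean ball, such that the average over $t$ of their length measures has a bounded density. By Fubini's theorem and Fatou's lemma, there are a $t$ and a subsequence along which $d\vP_k-d\vec\Psi_k$ is bounded in $W^{1,2}(\gamma_t)$ and tends to $0$ in $L^2(\gamma_t)$. It then tends to $0$ uniformly on $\gamma_t$. By (\ref{weak}), for $k$ large the segment from $d\vP_k$ to $d\vec\Psi_k$ consists of injective maps along $\gamma_t$. We conclude by (Q1).\bx

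\subsection{The parity of a branch point.}

\begin{Lm}\label{lm-par}
Let $\vx$ be as in theorem~\ref{th-branch} and let $\gamma$ be a small circle centered at $0$. Then $q_{\vx}(\gamma)=0$ if $\theta$ is odd, and $q_{\vx}(\gamma)=2$ if $\theta$ is even.\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-par}.}
Consider $\vx_r(z):=r^{-\theta}(\vx(rz)-\vx(r))$ on the annulus $1/2<|z|<2$. By (\ref{branch}), its conformal factor converges uniformly to $e^{\omega(0)}|z|^{\theta-1}$ as $r\to0$. A conformal immersion satisfies $|\nabla^2\vx|\le Ce^{\la}(|\nabla\la|+|\nabla\vec n|)$. Hence $\vx_r$ is bounded in $W^{2,2}$, while the Dirichlet energy of its Gauss map tends to $0$.

Any weak limit is therefore a conformal map into a plane, with conformal factor $e^{\omega(0)}|z|^{\theta-1}$. Up to a similarity it is $z\mapsto z^\theta$, which has rotation number $\theta$ on the unit circle. Lemma~\ref{lm-cont} gives the result.\bx

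\section{Immersions of energy close to $12\pi$ in every class.}

In this section we prove theorem~\ref{th-12}. We identify $\R^3$ with $\C\times\R$ and we set $A:=\{1\le|z|\le2\}$. All our constructions use the following observation.

\begin{itemize}
\item[(G)] Let $\vec u_j,\vec v_j:A\to\R^3$ be smooth maps converging in $C^2$ to the same map $(z^\theta,0)$, with $\theta\ge1$. Let $\eta$ be a smooth function equal to $1$ near $|z|=2$ and to $0$ near $|z|=1$. Then $\eta\vec u_j+(1-\eta)\vec v_j$ converges in $C^2$ to $(z^\theta,0)$. So for $j$ large it is an immersion of $A$, and its energy tends to $0$.
\end{itemize}
We take for $\vec u_j$ a blow-up of one surface at a point, and for $\vec v_j$ a blow-down of an end of another. Since $W$ is scale invariant, (G) joins the outer part of the first to the inner part of the second at an arbitrarily small cost.

\subsection{Adding a handle.}

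\begin{Lm}\label{lm-handle}
Let $\vP$ be a smooth immersion in a class $\cC$, with $\vP(p_1)=\vP(p_2)$ for two distinct points, and let $\ep>0$. By changing $\vP$ only near $p_1$ and $p_2$, one obtains an immersion of energy less than $W(\vP)+\ep$ in the class $\cC$ with one handle added.\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-handle}.}
Assume $\vP(p_i)=0$. In a suitable chart centered at $p_i$, the maps $\delta^{-1}\vP(\delta z)$ converge in $C^2(A)$ to $R_i(z,0)$ as $\delta\to0$, for some $R_i\in SO(3)$. Let $R_1'$ be the identity, and let $R_2'$ be either the identity or the rotation by $\pi$ about the real axis. Choose smooth paths $R_i(t)$ in $SO(3)$, equal to $R_i$ for $t\ge0$ and to $R_i'$ for $t\le-1$. Consider the maps
\[
z\longmapsto R_i\big(L^{-1}\log|z|\big)\,(z,0)\quad.
\]
They are planar outside $\{e^{-L}\le|z|\le1\}$. On this annulus their differential is an isometry up to $O(1/L)$, and their second derivatives are $O(1/(L|z|))$. For $L$ large they are therefore immersions, with energy $O(1/L)$. We insert them at $p_1$ and $p_2$ by (G). Both sheets are now horizontal flat discs near $0$.

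The two ends of a catenoid are the graphs of $\pm\,\mbox{arccosh}|z|$. Their blow-downs converge to $(z,0)$ in $C^2(A)$, and the catenoid has zero energy. By (G) we may replace two small flat discs by a piece of a catenoid. The total increase of energy is as small as we wish.

The two choices of $R'_2$ attach the tube with opposite orientations. For at least one of them the new surface is $\Sigma\,\#\,T^2$. The two gluing circles have $q=0$. Cutting along them gives back $\Sigma$, with its form $q$, and a sphere. By lemma~\ref{lm-cut}, $\beta$ is unchanged.\bx

\subsection{Triple covers of the round sphere.}

{\bf Proof of theorem~\ref{th-12}.}

\noindent{\bf First step : two branched immersions.} Let $\Pi:\C\cup\{\infty\}\to S^2\subset\R^3$ be the inverse stereographic projection. We use the maps
\[
\vP_S:=\Pi(z^3)\ \mbox{ on }\C\cup\{\infty\}\quad,\qquad\vP_T:=\Pi(\wp'(z))\ \mbox{ on }T^2=\C/(\Z+e^{i\pi/3}\Z)\quad.
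\]
Both cover the round sphere three times, so both have energy $12\pi$. The map $\vP_S$ has two branch points, each of multiplicity $3$.

For the hexagonal lattice the Weierstrass function satisfies $\wp'^2=4\wp^3-c$ with $c\ne0$. Hence $\wp$ has two simple zeros, and
\begin{equation}\label{wp}
\wp''=6\,\wp^2\quad.
\end{equation}
So $\vP_T$ has exactly three branch points, namely the pole and the two zeros of $\wp$. Each has multiplicity $3$.

Let $\gamma$ be a simple closed geodesic of $T^2$ avoiding these points. Since $\C$ is contractible, $d\Pi|_{\C}$ is homotopic through injective maps to the inclusion $\C\subset\R^3$. Thus $q_{\vP_T}(\gamma)$ can be computed from the planar map $\wp'$. By (\ref{wp}), the rotation number of $\wp'\circ\gamma$ is the winding number of $6\,\wp(\gamma)^2\dot\gamma$. This number is even, because $\dot\gamma$ is constant. Therefore
\begin{equation}\label{qT}
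q_{\vP_T}(\gamma)=2\qquad\mbox{for every such geodesic.}
\end{equation}

\medskip

\noindent{\bf Second step : minimal caps.} Put $p(z):=z^3/3+z^2+z$. Enneper's surface and Meeks' M\"obius strip \cite{Me} are given by
\[
\vec E(z):=\Big(\frac{z^3}3-\bar z\,,\ \Re\,z^2\Big)\quad,\qquad\vec M(z):=\Big(p(z)+p(-1/\bar z)\,,\ 2\,\Im\big(z+1/z\big)\Big)\quad.
\]
The first is defined on $\C$. The second is defined on the quotient of $\C\setminus\{0\}$ by $z\mapsto-1/\bar z$. Both maps are harmonic. Writing them as $(X,Z)$, the triple $(\p_zX,\p_z\bar X,\p_zZ)$ equals respectively
\[
(z^2,\,-1,\,z)\qquad\mbox{and}\qquad\Big((z+1)^2,\ \frac{(z-1)^2}{z^4},\ \frac{z^2-1}{i\,z^2}\Big)\quad.
\]
It never vanishes, and it satisfies $\p_zX\,\p_z\bar X+(\p_zZ)^2=0$. So both maps are conformal minimal immersions, and their energy is zero.

The core of $\vec M$ has $q=\pm1$. The mirror image of $\vec M$ in the horizontal plane has the opposite sign. We call these two strips $\vec M_+$ and $\vec M_-$ according to the sign. For each of the three caps $\vec V\in\{\vec E,\vec M_+,\vec M_-\}$ we have
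\[
3R^{-3}\,\vec V(Rz)\longrightarrow(z^3,0)\qquad\mbox{in }C^2(A)\mbox{ as }R\to\infty\quad.
\]

Let $\vP$ be $\vP_S$ or $\vP_T$. Near a branch point, after a rigid motion and in a suitable holomorphic coordinate $\zeta$, we have $\vP(\zeta)=(\zeta^3,0)+\vec F(\zeta^3)$, where $\vec F$ is smooth and vanishes to second order at $0$. Hence $\delta^{-3}\vP(\delta z)\to(z^3,0)$ in $C^2(A)$. By (G) we may replace a small disc around each branch point by any one of the three caps. The result is a smooth immersion, and its energy is less than $12\pi+\ep$ for any prescribed $\ep>0$.

\medskip

\noindent{\bf Third step : the classes obtained.} The gluing circles separate, so they have $q=0$ and lemma~\ref{lm-cut} applies. The sphere and the caps $\vec E$ contribute $0$ to $\beta$. A cap $\vec M_\pm$ contributes $\pm1$. By (\ref{qT}), $q=2$ on the three non zero classes of $H_1(T^2)$. The normalized sum (\ref{gauss}) for the torus is then $(1-3)/2=-1$, so the torus contributes $4$. We obtain the following classes, where $h$ denotes the number of projective planes.
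\[
\begin{array}{c|c|c|c}
\mbox{cover}&\mbox{caps}&\mbox{surface}&\beta\\\hline
\vP_S&\vec E,\ \vec E&S^2&0\\
\vP_S&\vec E,\ \vec M_\pm&h=1&\pm1\\
\vP_S&\vec M_\pm,\ \vec M_\pm\ \mbox{ (any signs)}&h=2&0,\ \pm2\\
\vP_T&\vec E,\ \vec E,\ \vec E&T^2&4\\
\vP_T&\vec E,\ \vec E,\ \vec M_\pm&h=3&4\pm1\\
\vP_T&\vec E,\ \vec M_+,\ \vec M_-&h=4&4
\end{array}
\]
By the list i), ii) of the introduction, every class is obtained from one of these by adding handles. Away from the caps our immersions still cover an open part of $S^2$ three times. So lemma~\ref{lm-handle} can be applied as many times as needed. This proves $W(\cC)\le12\pi$ for every $\cC$.

\medskip

\noindent{\bf Fourth step : odd Euler characteristic.} By Banchoff's theorem \cite{Ba}, the number of triple points of a generic immersion is congruent to $\chi(\Sigma)$ mod $2$. If $\chi(\Sigma)$ is odd, the Li-Yau inequality gives $W\ge12\pi$ for generic immersions. By continuity this holds for all immersions of $\Sigma$.

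Finally $12\pi<4\pi^2$, so the fourth line of the table disproves Kusner's conjecture. Theorem~\ref{th-12} is proved.\bx

\section{Existence of Minimizers in a Regular Homotopy Class.}

\subsection{Compactness below $12\pi$.}

In this subsection we prove the following result. No assumption is made on the conformal structures.

\begin{Prop}\label{pr-comp}
Let $\chi(\Sigma)\le0$, and let $\vP_k$ be smooth immersions of $\Sigma$ in a class $\cC$, with $W(\vP_k)\to w<12\pi$. Then there are closed connected surfaces $\Sigma_1,\dots,\Sigma_N$, all orientable if $\Sigma$ is, and conformal weak immersions $\vx_i$ of $\Sigma_i$, without branch points, such that
\[
W(\vx_i)\le w\ \mbox{ for each }i\quad,\qquad\sum_i\beta(\vx_i)=\beta(\cC)\quad,\qquad\sum_ib(\Sigma_i)\le b(\Sigma)\quad.
\]\bx
\end{Prop}

Each $\vx_i$ will be obtained with its own M\"obius normalization. For this we need a version of the argument of \cite[section 3]{Ri2} which applies to a part of the surface.

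\begin{Lm}\label{lm-norm}{\bf [Normalization lemma]}
Let $\vP_k$ be smooth immersions of $\Sigma$ with $W(\vP_k)\le\Lambda$. Let $\Sigma'$ be a closed connected surface with a smooth conformal structure, and let $P\subset\Sigma'$ be finite. Let $\psi_k$ be embeddings into $\Sigma$ of open sets exhausting $\Sigma'\setminus P$. Assume that the conformal structures induced by $\vP_k\circ\psi_k$ converge smoothly on compact sets to that of $\Sigma'$.

Then, along a subsequence, there are orientation preserving M\"obius transformations $\Xi_k$, with poles off $\vP_k(\Sigma)$, and a finite set $S\supset P$, such that
\[
\Xi_k\circ\vP_k\circ\psi_k\rightharpoonup\vx\qquad\mbox{in }W^{2,2}_{loc}(\Sigma'\setminus S)\quad,
\]
with locally uniform constants in (\ref{weak}). The limit $\vx$ is conformal, and it satisfies the assumptions of theorem~\ref{th-branch} at each point of $S$. The energy is lower semicontinuous on every open set with compact closure in $\Sigma'\setminus P$. In particular $W(\vx)\le\liminf W(\vP_k)$.\bx
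\end{Lm}
{\bf Proof of lemma~\ref{lm-norm}.}
Fix a smooth probability measure $\nu$ with compact support in $\Sigma'\setminus P$, and let $\nu_k$ be its image by $\vP_k\circ\psi_k$. This measure has compact support and no atoms. After a dilation and a translation we may therefore assume
\begin{equation}\label{levy}
\nu_k(B_1(0))\ge\frac12\quad,\qquad\nu_k(B_{1/2}(y))<\frac12\quad\mbox{for all }y\in\R^3\quad.
\end{equation}

There are $\rho=\rho(\Lambda)>0$ and $y_k\in B_1(0)$ such that $B_\rho(y_k)$ does not meet $\vP_k(\Sigma)$. Indeed, by Simon's monotonicity formula \cite{Si}, the area of the surface in $B_1(0)$ is at most $C\Lambda$. By the same formula, if $B_\rho(y)$ meets the surface, then in $B_{2\rho}(y)$ the sum of the energy and of $\rho^{-2}$ times the area is at least a universal $c>0$. The ball $B_1(0)$ contains about $\rho^{-3}$ disjoint balls $B_{2\rho}(y)$. If all the corresponding $B_\rho(y)$ met the surface, we would get $\rho^{-3}\le C\Lambda(\rho^{-2}+1)$, which fails for small $\rho$.

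Let $\Xi_k$ be the inversion $x\mapsto(x-y_k)/|x-y_k|^2$ followed by a fixed linear reflection. Then $\Xi_k\circ\vP_k$ takes values in $\overline{B}_{1/\rho}(0)$. Its area is at most $\rho^{-2}\Lambda$, by the identity $\mbox{Area}=-\int\vec H\cdot\vP\,dvol_g$ and the Cauchy-Schwarz inequality. By (\ref{GB}), its second fundamental form is bounded in $L^2$.

Put $\vx_k:=\Xi_k\circ\vP_k\circ\psi_k$. Along a subsequence the measures $|\vec{\mathbb I}_k|^2dvol_{g_k}$ of $\vx_k$ converge on $\Sigma'\setminus P$. Let $S$ be the union of $P$ and of the finitely many atoms of the limit which have mass at least $\pi$. Smoothly converging conformal structures admit smoothly converging isothermal charts. In such charts, theorem~\ref{th-conf} applies near each point of $\Sigma'\setminus S$. Its two alternatives exclude each other on overlaps, and $\Sigma'\setminus S$ is connected. So, along a diagonal subsequence, the same alternative holds everywhere.

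In the first alternative a subsequence of $\vx_k$ converges $\nu$-almost everywhere to a constant. If this constant is $0$, then $|\vP_k\circ\psi_k-y_k|\to\infty$ in measure, against the first inequality in (\ref{levy}). Otherwise $\vP_k\circ\psi_k-y_k$ converges in measure to a point of $\R^3$, against the second inequality.

Hence the second alternative holds. In isothermal charts the energy is $\frac14\int e^{-2\la_k}|\Delta\vx_k|^2$, where $\la_k$ is locally bounded and converges in measure. So the energy is lower semicontinuous, and the same is true of the area and of $\int|\vec{\mathbb I}|^2dvol_g$. The lemma follows.\bx

\medskip

\noindent{\bf Proof of proposition~\ref{pr-comp}.}
Apply lemma~\ref{lm-DM} to the conformal structures induced by $\vP_k$. It gives two-sided curves $\gamma_k^1,\dots,\gamma_k^r$, closed surfaces $\Sigma_i$, finite sets $P_i\subset\Sigma_i$ and diffeomorphisms $\psi_k^i$. We first show that these curves are not twisted.

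\begin{Lm}\label{lm-neck}
For $k$ large, $q_{\vP_k}(\gamma^j_k)=0$ for every $j$.\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-neck}.}
Otherwise there is a $j$ such that $q_{\vP_k}(\gamma_k^j)=2$ along a subsequence. By (Q2), the curve $\gamma^j_k$ is then not null homologous, so it does not separate $\Sigma$.

This curve is the core of a conformal annulus $\psi_k:\{e^{-T_k}<|z|<e^{T_k}\}\to\Sigma$, with $T_k\to\infty$. Apply lemma~\ref{lm-norm} with $\Sigma'=\C\cup\{\infty\}$ and $P=\{0,\infty\}$. We keep the notation $\vP_k$ for $\Xi_k\circ\vP_k$, which has the same energy and the same form $q$. Let $\vx$ be the limit.

All the circles $\psi_k(\{|z|=s\})$ are isotopic to $\gamma_k^j$. By lemmas~\ref{lm-cont} and~\ref{lm-par}, the multiplicities $\theta(0)$ and $\theta(\infty)$ of $\vx$ are both even. By (\ref{LY}) we get
\begin{equation}\label{8pi}
W(\vx)\ge8\pi\qquad\mbox{and}\qquad d:=|\vx(0)-\vx(\infty)|>0\quad,
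\end{equation}
since $\vx(0)=\vx(\infty)$ would give $W(\vx)\ge16\pi$.

Let $s>0$ be small, and set
\[
A_s:=\{s<|z|<1/s\}\quad,\qquad\Sigma_k^s:=\Sigma\setminus\psi_k(A_s)\quad.
\]
The compact surface $\Sigma_k^s$ is connected, because $\gamma_k^j$ does not separate. Away from $S$, the maps $\vP_k\circ\psi_k$ converge to $\vx$ locally uniformly and in $W^{1,2}_{loc}$, and $\vx$ is Lipschitz. So for almost every small $s$, along a subsequence, the two curves forming $\vP_k(\p\Sigma_k^s)$ have length at most $Cs$. They lie within distance $d/4$ of $\vx(0)$ and of $\vx(\infty)$ respectively.

By connectedness, $\vP_k(\Sigma^s_k)$ contains a point equidistant from $\vx(0)$ and $\vx(\infty)$. This point is at distance at least $d/4$ from both boundary curves. Lemma~\ref{lm-mon} then gives
\[
W\big(\vP_k|_{\Sigma_k^s}\big)\ge4\pi-C\,s/d\quad.
\]
Adding the energy of $\psi_k(A_s)$ and using lower semicontinuity, we obtain
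\[
w\ge W(\vx|_{A_s})+4\pi-C\,s/d\quad.
\]
Let $s\to0$. By (\ref{8pi}) we get $w\ge12\pi$, a contradiction.\bx

\medskip

\noindent{\bf Proof of proposition~\ref{pr-comp} continued.}
For each $i$, apply lemma~\ref{lm-norm} to $\Sigma_i$, $P_i$ and $\psi_k^i$. We obtain a limit $\vx_i$ with $W(\vx_i)\le w$, and a finite set $S_i\supset P_i$.

Let $a\in S_i$ and let $\gamma$ be a small circle around $a$. If $a\notin P_i$, then $\psi^i_k(\gamma)$ bounds a disc in $\Sigma$. If $a\in P_i$, then $\psi_k^i(\gamma)$ is isotopic to one of the $\gamma_k^j$. In both cases $q_{\vP_k}(\psi_k^i(\gamma))=0$ for $k$ large, by (Q2) or by lemma~\ref{lm-neck}. The transformations $\Xi_k$ preserve $q$, so lemma~\ref{lm-cont} gives $q_{\vx_i}(\gamma)=0$. By lemma~\ref{lm-par}, $\theta(a)$ is odd. By (\ref{LY}), $\theta(a)\le w/4\pi<3$. Hence
\[
\theta(a)=1\qquad\mbox{for every }a\in S_i\quad.
\]
By (\ref{branch}) the function $\la$ is bounded near $a$. So $\vx_i$ is a weak immersion of the whole surface $\Sigma_i$.

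Choose a basis of $H_1(\Sigma_i)$ made of simple closed curves which avoid $S_i$. By lemma~\ref{lm-cont}, for $k$ large the form $q_{\vx_i}$ agrees on this basis with the form induced by $q_{\vP_k}$. By (Q2) the two forms are equal. Lemma~\ref{lm-cut}, applied to the curves $\gamma_k^j$, now gives the two remaining assertions. If $\Sigma$ is orientable, so are the pieces $\Sigma_i$.\bx

\subsection{Minimizing the Willmore energy in a class.}

{\bf Proof of theorem~\ref{th-ex}.}

\noindent{\bf First step : the energy is below $12\pi$.} Only the case $\beta=\pm2$ needs a proof. Lawson's minimal Klein bottle $\tau_{2,1}$ in $S^3$ \cite{La} is
\[
\vec\Psi(x,y)=(\cos2x\cos y,\ \sin2x\cos y,\ \cos x\sin y,\ \sin x\sin y)\quad,
\]
where $(x,y)$ is identified with $(x,y+2\pi)$ and with $(x+\pi,-y)$. The induced metric is $(1+3\cos^2y)\,dx^2+dy^2$. Since $\vec\Psi$ is minimal, the energy of a stereographic image is equal to its area:
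\begin{equation}\label{lawson}
\pi\int_0^{2\pi}\sqrt{1+3\cos^2y}\ dy\le2\pi^2\sqrt{5/2}<10\pi\quad.
\end{equation}

The curve $\{x=0\}$ is two-sided and does not separate. Its image is a great circle, along which $\p_x\vec\Psi=(0,2\cos y,0,\sin y)$ makes one full turn in the constant normal plane. So $q=2$ on this curve. Its homology class is the sum of two disjoint one-sided classes which form a basis of $H_1$. By (Q2), $q$ takes the same value $\pm1$ on both, and hence $\beta=\pm2$. The mirror image gives the other sign.

An immersion with $\beta\ne0$ has a double point, by (Q3). So lemma~\ref{lm-handle} gives
\begin{equation}\label{mono}
W(\cC)\le W(\cC')\qquad\mbox{if $\beta\neq0$ and $\cC$ is obtained from $\cC'$ by adding handles.}
\end{equation}
By (\ref{lawson}) and (\ref{mono}), $W(\cC)<10\pi$ for every class with $\beta=\pm2$.

\medskip

\noindent{\bf Second step : a weak minimizer.} Apply proposition~\ref{pr-comp} to a minimizing sequence in $\cC$. By (\ref{relax}) and theorem~\ref{th-12}, no $\Sigma_i$ has odd Euler characteristic. So all the $\beta(\vx_i)$ are even, and their sum is $\beta(\cC)$.

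If $\beta(\cC)=\pm2$, one of them is congruent to $2$ mod $4$. After a reflection it equals $\beta(\cC)$, and the corresponding surface is non orientable. If $\Sigma$ is orientable and $\beta(\cC)=4$, each $\beta(\vx_i)$ is $0$ or $4$, and one of them is $4$.

In both cases call $\vx$ this immersion, $\Sigma'$ its domain and $\cC'$ its class. The numbers $b(\Sigma')\le b(\Sigma)$ are both even, and $\Sigma'$ is orientable exactly when $\Sigma$ is. So $\cC$ is obtained from $\cC'$ by adding handles. By (\ref{mono}) and (\ref{relax}),
\[
W(\cC)\le W(\cC')\le W(\vx)\le W(\cC)\quad,
\]
and these quantities are all equal.

\medskip

\noindent{\bf Third step : regularity.} Let $\vec w$ be smooth. By lemma~\ref{lm-moll}, for $|t|$ small $\vx+t\vec w$ is a weak immersion in the class $\cC'$. By (\ref{relax}), $W(\vx+t\vec w)\ge W(\vx)$. Theorem~\ref{th-reg} shows that $\vx$ is a smooth Willmore immersion. Its mollifications converge to it in $C^1$, so it belongs to $\cC'$ in the classical sense.

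\medskip

\noindent{\bf Fourth step : the lower bound.} Since $\beta\ne0$, $\vx$ has a double point, and $W(\vx)\ge8\pi$. Assume that equality holds. Then the inversion centered at this point maps $\vx$ to a complete connected minimal surface of finite total curvature with two embedded ends (this is the equality case of the Li-Yau inequality, see \cite{Ku2}).

This minimal surface has density $2$ at infinity. If it had a double point, the monotonicity formula would force it to be a cone, hence a pair of planes, which is impossible. So it is properly embedded and in particular orientable. By Schoen's theorem \cite{Sc} it is a catenoid. Then $\Sigma'$ is a sphere, which contradicts $\beta\neq0$. Theorem~\ref{th-ex} is proved.\bx

\medskip

\noindent{\bf Proof of corollary~\ref{co}.}
Let $\cC$ be a class of figure-eight Klein bottles, or the class of twisted tori. Removing a handle would leave a sphere, which has $\beta=0$. So $\cC'=\cC$ whenever theorem~\ref{th-ex} applies. The upper bounds are (\ref{lawson}) and theorem~\ref{th-12}.\bx

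\appendix
\section{Appendix}

\begin{Lm}\label{lm-moll}
Let $\vP$ be a weak immersion of a closed surface. Let $\vP^\ep$ be obtained by convolution at scale $\ep$ in a fixed finite atlas, with a fixed partition of unity. For small $\ep$, the $\vP^\ep$ form a continuous family of smooth immersions satisfying (\ref{weak}) with the constant $c_0/2$. Moreover $\vP^\ep\to\vP$ in $W^{2,2}$ and $W(\vP^\ep)\to W(\vP)$. If $\vec w$ is smooth and $|t|$ is small, then $\vP+t\vec w$ is a weak immersion in the same class as $\vP$. The statements on $\vP^\ep$ also hold on compact subsets of an open surface.\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-moll}.}
We follow the usual argument for maps of vanishing mean oscillation (see \cite{KL}). Up to an error $O(\ep)$, $d\vP^\ep(x)$ is an average of $d\vP$ over $B_{C\ep}(x)$, with a weight bounded by $C\ep^{-2}$. The Poincar\'e inequality gives
\[
\ep^{-2}\int_{B_{C\ep}(x)}|d\vP-d\vP^\ep(x)|^2\le C\int_{B_{C\ep}(x)}|\nabla^2\vP|^2+C\ep^2\quad.
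\]
The right-hand side tends to $0$ uniformly in $x$. So $d\vP^\ep(x)$ is uniformly close to a value of $d\vP$ which satisfies (\ref{weak}). This proves the first assertion.

The convergence in $W^{2,2}$ is standard. The integrand of $W$ is a quadratic polynomial in the second derivatives, whose coefficients are continuous functions of the first derivatives and remain bounded under (\ref{weak}). The convergence of the energies follows by dominated convergence.

Finally $(\vP+t\vec w)^\ep=\vP^\ep+t\vec w^\ep$, and $\vec w^\ep$ is bounded in $C^1$. So these maps are immersions for all $|t|\le t_0$, with $t_0$ independent of $\ep$.\bx

\begin{Lm}\label{lm-mon}
Let $\vP$ be a smooth immersion of a compact surface $\Omega$ with boundary, and let $y\in\vP(\Omega)\setminus\vP(\p\Omega)$. Then
\[
4\pi\le W(\vP)+2\int_{\p\Omega}\frac{dl_g}{|\vP-y|}\quad.
\]\bx
\end{Lm}
{\bf Proof of lemma~\ref{lm-mon}.}
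This is Simon's argument \cite{Si}. Take $y=0$ and $X=x/|x|^2$. The tangential divergence of $X$ is $2|X^\perp|^2$, where $X^\perp$ denotes the normal part. Apply the divergence theorem outside a small ball centered at $0$, and let its radius tend to $0$. If $k\ge1$ is the number of preimages of $0$ and $\vec\nu$ is the outer conormal, we get
\[
2\pi k=-\int_\Omega\big(2|X^\perp|^2+2\,\vec H\cdot X^\perp\big)\,dvol_g+\int_{\p\Omega}X\cdot\vec\nu\ dl_g\quad.
\]
We conclude with $-2|X^\perp|^2-2\,\vec H\cdot X^\perp\le|\vec H|^2/2$.\bx

\begin{Lm}\label{lm-DM}
Let $\chi(\Sigma)\le0$ and let $c_k$ be smooth conformal structures on $\Sigma$. Along a subsequence there are closed connected conformal surfaces $\Sigma_1,\dots,\Sigma_N$, finite sets $P_i\subset\Sigma_i$, and disjoint two-sided simple closed curves $\gamma_k^1,\dots,\gamma_k^r$ in $\Sigma$, with $r\ge0$, which have the following properties.
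\begin{itemize}
\item[i)] Each $\gamma_k^j$ is the core of an annulus which is $c_k$-conformal to $\{e^{-T_k}<|z|<e^{T_k}\}$, with $T_k\to\infty$.
\item[ii)] The components of $\Sigma\setminus\bigcup_j\gamma_k^j$ are the images of diffeomorphisms $\psi_k^i$ defined on $\Sigma_i\setminus P_i$. The structures $(\psi_k^i)^*c_k$ converge smoothly on compact sets to the conformal structure of $\Sigma_i$.\bx
\end{itemize}
\end{Lm}
{\bf Proof of lemma~\ref{lm-DM}.}
For $\chi(\Sigma)<0$ this is the Deligne-Mumford compactness theorem for the hyperbolic metrics in the classes $c_k$, together with the collar lemma. See \cite[chapter IV]{Hu}, and \cite{Sep} for non orientable surfaces. The curves $\gamma_k^j$ are the two-sided geodesics whose length tends to $0$, together with one curve for each one-sided geodesic whose length tends to $0$. Such a one-sided geodesic has a collar which is a M\"obius band of modulus tending to infinity. We take a curve parallel to the boundary of this band, conformally halfway to its core. The piece it cuts off converges to a punctured projective plane.

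For $\chi(\Sigma)=0$ use flat metrics. If they converge up to scaling and diffeomorphisms, take $r=0$. A degenerating torus is cut along a shortest closed geodesic, and the remaining cylinder converges to a twice punctured sphere. A flat Klein bottle is, up to scaling, the quotient of $\R^2$ by $(x,y)\mapsto(x,y+t_k)$ and $(x,y)\mapsto(x+1,-y)$. If $t_k\to0$, cutting along $\{x=0\}$ gives again a twice punctured sphere in the limit. If $t_k\to\infty$, cutting along $\{y=t_k/4\}$ gives two punctured projective planes.\bx

\end{document}
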